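\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\setlist[enumerate]{label=(\roman*),font=\normalfont}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\def\Z{\mathbb Z}
\def\N{\mathbb N}
\def\F{\mathbb F}
\def\A{\mathbb A}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\G{\mathbb G}
\def\Sph{\mathbb S}
\def\1{\mathbf 1}
\def\h{\mathrm h}
\def\C{\mathcal C}
\def\L{\mathrm L}
\def\K{\mathrm K}
\def\HZ{\mathrm H\mathbb Z}
\def\MGL{\mathrm{MGL}}
\def\PMGL{\mathrm{PMGL}}
\def\KGL{\mathrm{KGL}}
\def\MS{\mathrm{MS}}
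\def\SH{\mathrm{SH}}
\def\Sp{\mathrm{Sp}}
\def\CAlg{\mathrm{CAlg}}
\def\Map{\mathrm{Map}}
\def\map{\mathrm{map}}
\def\Hom{\mathrm{Hom}}
\def\QCoh{\mathrm{QCoh}}
\def\Vect{\mathrm{Vect}}
\def\FG{\mathrm{FG}}
\def\Mfg{\mathcal M_{\mathrm{fg}}}
\def\Cob{\mathcal F}
\def\Zp{\Z_{(p)}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\cofib}{cofib}

\title{Formal groups and algebraic cobordism at the characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every formal group law over a $\Zp$-algebra, Landweber exact or not, is realized by a motivic $\E_\infty$-ring spectrum over $\F_p$, and that this realization is fully faithful. Consequently, the $p$-local algebraic K-theory of a qcqs derived $\F_p$-scheme is the fiber at $\widehat\G_m$ of a quasi-coherent sheaf of $\E_\infty$-algebras on the moduli stack of formal groups. We use this to compute spaces of $\E_\infty$-orientations and, for $p$ odd, to express the mod $p^r$ motivic stable stems of any field of characteristic $p$ in terms of the cohomology of this stack. We also prove that the Snaith isomorphism for periodic algebraic cobordism is $\E_1$ over every derived scheme, and that it becomes $\E_\infty$ over $\F_p$ after $\A^1$-localization and localization at $p$.
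\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article we study the multiplicative structure of algebraic cobordism at the prime $p$ over schemes of characteristic $p$. We find that it is governed exactly by the ordinary category of formal groups: the obstructions to commutativity that are familiar from chromatic homotopy theory do not occur.

Annala, Hoyois, and Iwasa \cite{AHI} construct $\E_\infty$-algebras $\MGL$ and $\PMGL$ in the $\infty$-category $\MS_S$ of non-$\A^1$-invariant motivic spectra, with a view toward $p$-adic cohomology theories. They prove three theorems about them: a universal property, a Conner--Floyd isomorphism, and a Snaith theorem. All three are statements about homotopy categories or cohomology groups. In general this is unavoidable, as one sees by Betti realization. Orientations need not lift to $\E_\infty$-maps \cite{Ando}, the Brown--Peterson spectrum is not an $\E_\infty$-ring \cite{Lawson,Senger}, and the two sides of the Snaith isomorphism are different $\E_\infty$-rings \cite{HY}. Our aim is to give $\E_\infty$ versions of all three theorems at the characteristic.

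Let $\C=\SH(\F_p)_{(p)}$ be the $p$-local stable $\A^1$-homotopy $\infty$-category of $\F_p$. Write $\Sph$ for its unit, $\Gamma=\map(\Sph,-)$, and $P\in\CAlg(\C)$ for the image of $\PMGL$. A periodic orientable ring $E$ in $\C$ has a formal group $G_E$ over $\pi_0\Gamma(E)$. Let $\FG$ be the category of pairs $(R,G)$, where $R$ is a $\Zp$-algebra and $G$ is a one-dimensional commutative formal group over $R$ that admits a coordinate.

\begin{theorem}[Realization of formal groups, Theorem~\ref{thm:realization}]\label{intro:realization}
There is a fully faithful functor
\[
\FG\to\CAlg(\C),\qquad (R,G)\mapsto E(R,G).
\]
Its essential image consists of the cellular periodic orientable algebras $E$ such that $\Gamma(E)$ is discrete, and its inverse is $E\mapsto(\Gamma(E),G_E)$.
\end{theorem}

No flatness is assumed. For example, the algebraic Morava K-theories are $\E_\infty$-rings in characteristic $p$, and their stabilizer groups act on them by $\E_\infty$-automorphisms.

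An object $Y\in\C$ can be regarded as an object of $\MS_{\F_p}$ and pulled back to any derived $\F_p$-scheme $X$. We call the result $Y_X\in\MS_X$ and write $\Gamma(X,Y)$ for its spectrum of global sections. This cohomology theory is in general not $\A^1$-invariant on singular schemes. We have $P_X\simeq\Sph_X\otimes\PMGL$. Let $\L$ be the Lazard ring and $\Mfg$ the stack of formal groups over $\Zp$.

\begin{theorem}[$\E_\infty$ Conner--Floyd isomorphism, Theorem~\ref{thm:CF}]\label{intro:CF}
For every qcqs derived $\F_p$-scheme $X$ there is an algebra $\Cob(X)\in\CAlg(\QCoh(\Mfg))$, natural in $X$, whose pullback to $\Spec\L_{(p)}$ is $\Gamma(X,P)$. Its fiber at $\widehat\G_m$ is $\K(X)_{(p)}$. In particular, there is an isomorphism of $\E_\infty$-rings
\[
\Gamma(X,P)\otimes_{\L_{(p)}}\Zp\simeq\K(X)_{(p)}.
\]
If $X$ is smooth, the fiber at $\widehat\G_a$ is the periodic $p$-local motivic cohomology of $X$.
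\end{theorem}

Next we describe $\E_\infty$-maps out of $\MGL$. For an $\E_\infty$-ring $B$, let $\G_a(B)=\Map_{\CAlg(\Sp)}(\Sigma^\infty_+\N,B)$ be its anima of \emph{strict elements}.

\begin{theorem}[$\E_\infty$-orientations, Theorem~\ref{thm:orientations}]\label{intro:orientations}
Let $S$ be a derived $\F_p$-scheme and let $E\in\CAlg(\MS_S)$ be a $P_S$-algebra, for example a $\KGL_{(p)}$-algebra. Then
\[
\Map_{\CAlg(\MS_S)}(\MGL,E)\simeq\prod_{i\geq 1}\G_a(\Gamma(S,E)).
\]
\end{theorem}

Thus every orientation of $\KGL_{(p)}$ over $\F_p$ is an $\E_\infty$-orientation in a unique way.

In \cite[Remark 9.5]{AHI} it is asked whether the two sides of the Snaith isomorphism agree as $\E_1$-algebras. We answer this over any base, and we obtain more at the characteristic.

\begin{theorem}[Structured Snaith theorem, Theorem~\ref{thm:Snaith}]\label{intro:Snaith}
Let $S$ be a derived scheme and let
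\[
\sigma\colon\PMGL\simeq\Sigma^\infty_{\P^1}\Vect_{\infty,+}[\beta^{-1}]
\]
be the isomorphism in $\CAlg(\h\MS_S)$ of \cite[Theorem 9.3]{AHI}.
\begin{enumerate}
\item The map $\sigma$ lifts to an isomorphism of $\E_1$-algebras.
\item If $S$ is an $\F_p$-scheme, then $\Sph_S\otimes\sigma$ lifts canonically to an isomorphism of $\E_\infty$-algebras.
\end{enumerate}
\end{theorem}

Finally, the global sections of $\Cob(X)$ recover stable cohomotopy. Let $\omega$ be the line bundle of invariant differentials on $\Mfg$.

\begin{theorem}[Descent to the sphere, Theorems~\ref{thm:descent} and~\ref{thm:fields}]\label{intro:sphere}
Let $p$ be odd.
\begin{enumerate}
\item If $X$ is smooth of finite type over $\F_p$, then $\Gamma(X,\Sph)\simeq\mathrm R\Gamma(\Mfg,\Cob(X))$.
\item If $k$ is a field of characteristic $p$ and $r\geq 1$, there are isomorphisms of abelian groups
\[
\pi_{a,b}(\Sph/p^r)(k)\simeq\bigoplus_{j\geq 0}H^{2b-a+j}(\Mfg,\omega^{b+j}/p^r)\otimes\K^{\mathrm M}_j(k).
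\]
\end{enumerate}
\end{theorem}

\begin{remark}
These results have the following limits. Apart from Theorem~\ref{intro:Snaith}(i), they rest on the Hopkins--Morel isomorphism at the characteristic, proved in the recent preprint \cite{BH} of Bachmann and Hopkins. That is the deep input, and the arguments we add to it are short. In Theorems~\ref{intro:CF} and~\ref{intro:Snaith}(ii) we work with modules over $\Sph_S$. Whether $\Sph_S$ is simply the $p$-local unit of $\MS_S$ is a case of the question in \cite[Remark 1.6]{Atiyah}; see \cite{Burghardt} for results away from the characteristic. We neither prove nor use this. We do not treat $p=2$ in Theorem~\ref{intro:sphere}. Finally, we make no progress on what is perhaps the main open problem at the characteristic, the dualizability of compact motivic spectra without resolution of singularities.
\end{remark}

\subsection*{Related work}
The principle that motivic spectra with coefficients concentrated in bidegrees $(2n,n)$ are algebraic is not ours. It was developed for the cofiber of $\tau$ over $\mathbb C$ by Gheorghe \cite{Gheorghe} and by Gheorghe, Wang, and Xu \cite{GWX}, and for the Chow truncation of the sphere over a field, with the characteristic inverted, by Bachmann, Kong, Wang, and Xu \cite{BKWX}. In those settings one must first replace the sphere by a quotient, which changes the cohomology theories involved. Over $\F_p$ at the prime $p$ no quotient is needed, so the principle applies to K-theory and cobordism themselves. That the sphere over $\F_p$ should behave like the cofiber of $\tau$ has, to our knowledge, been expected by experts, and we claim no originality for Theorem~\ref{thm:descent}(ii), which is the direct analogue of the main result of \cite{GWX}. Away from the characteristic, the stable stems of general fields are studied in \cite{BBX}.

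Landweber exact formal groups are realized by motivic spectra in \cite{NSO,Atiyah}, with multiplications defined up to homotopy and phantom maps. In topology, the space of $\E_\infty$-orientations is described by the tower of Hopkins and Lawson \cite{HL}, and the Snaith isomorphism is known to be $\E_2$ \cite{HY}, by methods related to \cite{CM}. Those methods use the vanishing of odd homotopy groups, which is not available over a general base.

\subsection*{Conventions and notation}
Schemes are derived. We use the Nisnevich-local version of $\MS_S$, as in \cite{Atiyah}. The proof of Theorem~\ref{intro:Snaith}(i) also works verbatim in the Zariski-local version of \cite{AHI}. Tensor products are derived, and $\QCoh$ is the stable $\infty$-category of quasi-coherent sheaves. A \emph{homotopy ring} is a commutative algebra in the homotopy category.

We write $M\in\CAlg(\C)$ for the image of $\MGL$, so that $P\simeq\bigoplus_{n\in\Z}\Sigma^{2n,n}M$. For $Y\in\C$ we set $\pi_{a,b}Y=[\Sigma^{a,b}\Sph,Y]$, and we call $a-b$ the \emph{stem} of this group. Connectivity refers to the homotopy t-structure. If $Y$ is $n$-connective, its homotopy groups over any field vanish in stems $<n$, and $\Gamma(X,Y)$ is $(n-\dim X)$-connective for $X$ smooth \cite{MorelConn}. An object is \emph{cellular} if it lies in the localizing subcategory generated by the $\Sigma^{a,b}\Sph$; the functor $\pi_{**}$ is conservative on such objects. The spectra $M$, $P$, and $\KGL_{(p)}$ are cellular \cite{DI}.

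The functor $\Gamma\colon\C\to\Sp$ preserves colimits. Its left adjoint is symmetric monoidal, and we omit it from the notation. Thus every $E\in\CAlg(\C)$ is an algebra over the $\E_\infty$-ring $\Gamma(E)$.

\section{The cobordism ring of \texorpdfstring{$\F_p$}{Fp}}

We use the following result.

\begin{theorem}[{Bachmann--Hopkins \cite[Theorem 7.2]{BH}}]\label{thm:BH}
There are polynomial generators $t_i\in\L_i$ of the Lazard ring such that the orientation of $\HZ$ induces an isomorphism $\MGL/(t_1,t_2,\dotsc)\simeq\HZ$ in $\SH(\F_p)$.
\end{theorem}

Set $M_n=M/(t_1,\dotsc,t_n)$. We have cofiber sequences of $M$-modules
\begin{equation}\label{eqn:tower}
\Sigma^{2n,n}M_{n-1}\xrightarrow{t_n}M_{n-1}\to M_n,
\end{equation}
and the colimit of the $M_n$ is $\HZ_{(p)}$. Since $M$ is connective \cite[Section 3]{Hoyois}, so is every $M_n$.

The diagonal part of the next computation also appears in \cite{BH}. We need the vanishing off the diagonal, so we give the argument.

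\begin{proposition}\label{prop:coefficients}
The map $\L_{(p)}\to\pi_{**}M$ classifying the formal group law of $M$ is an isomorphism, where $\L_n$ is placed in bidegree $(2n,n)$.
\end{proposition}

\begin{proof}
For $n>0$, the motivic complex $\Z(n)(\F_p)$ vanishes rationally, because the higher K-groups of $\F_p$ are finite \cite{Quillen}. It vanishes mod $p$ by \cite{GL}. Hence it vanishes $p$-locally, and $\pi_{**}\HZ_{(p)}=\Zp$.

Let $C_n$ be the cokernel of the $\L$-linear map $\L_{(p)}\to\pi_{**}M_n$. It is concentrated in nonnegative stems. By \eqref{eqn:tower}, the map $C_{n-1}/t_nC_{n-1}\to C_n$ is injective. Fix $N\geq 0$. As $t_n$ raises the stem by $n>0$, induction on the stem shows that $C_{n-1}$ vanishes in stems $\leq N$ whenever $C_n$ does. Again by \eqref{eqn:tower}, the map $M_N\to\HZ_{(p)}$ is an isomorphism in stems $\leq N$, so $C_N$ vanishes in these stems. Therefore so does $C_0$. Since $N$ is arbitrary, $\L_{(p)}\to\pi_{**}M$ is surjective.

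The composite
\[
\L_{(p)}\to\pi_{**}M\to\pi_{**}(\HZ\otimes M)=\Zp[b_1,b_2,\dotsc]
\]
classifies the formal group law with exponential $x+\sum_{i\geq1} b_ix^{i+1}$ \cite[Proposition 7.9]{AHI}. It is injective by Lazard's theorem.
\end{proof}

\section{Rigidity of multiplicative structures}

\begin{definition}
An object $Y\in\C$ is \emph{free} if $M\otimes Y$ is a direct sum of modules $\Sigma^{2n,n}M$, as an $M$-module in $\h\C$. It is \emph{projective} if it is a retract of a free object. An object $E\in\C$ is \emph{coconnective} if $\pi_{a,b}E=0$ for $a>2b$.
\end{definition}

Projective objects are closed under tensor products. The spectra $M$ and $P$ are free by \cite[Corollary 7.10]{AHI}, and they are coconnective by Proposition~\ref{prop:coefficients}.

\begin{lemma}\label{lem:discrete}
Let $E\in\C$ be a coconnective orientable homotopy ring. If $Y$ lies in the closure of the projective objects under colimits, then the anima $\Map(Y,E)$ is discrete.
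\end{lemma}

\begin{proof}
Discrete anima are closed under limits and retracts, so we may assume that $M\otimes Y\simeq\bigoplus_\alpha\Sigma^{2n_\alpha,n_\alpha}M$. An orientation makes $E$ an $M$-module in $\h\C$ \cite[Theorem 7.5]{AHI}. Hence
\[
[\Sigma^iY,E]=\Hom_M(M\otimes\Sigma^iY,E)=\prod_\alpha\pi_{2n_\alpha+i,n_\alpha}E,
\]
which vanishes for $i>0$.
\end{proof}

\begin{proposition}[Rigidity]\label{prop:rigidity}
\leavevmode
\begin{enumerate}
\item Let $B,E\in\CAlg(\C)$, with $B$ projective and $E$ coconnective and orientable. Then the map
\[
\Map_{\CAlg(\C)}(B,E)\to\Hom_{\CAlg(\h\C)}(B,E)
\]
is an isomorphism.
\item A projective coconnective orientable homotopy ring has a contractible anima of $\E_\infty$-refinements.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The monadic resolution of $B$ expresses $\Map_{\CAlg(\C)}(B,E)$ as the totalization of a cosimplicial anima with terms $\Map(\Sym^{\circ n}B,E)$, where $\Sym Y=\bigoplus_m(Y^{\otimes m})_{\h\Sigma_m}$. The closure of the projective objects under colimits is stable under tensor products, hence under $\Sym$. By Lemma~\ref{lem:discrete}, all terms are discrete. The totalization is thus an equalizer of sets: it consists of the classes $f\colon B\to E$ for which the composites
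\[
\Sym B\to\Sym E\to E\qquad\text{and}\qquad\Sym B\to B\to E
\]
are homotopic. Since $\Map(B^{\otimes m},E)$ is discrete, its $\Sigma_m$-homotopy fixed points form a subset of it. The condition can therefore be tested on each $B^{\otimes m}$, where it says that $f$ is a morphism of homotopy rings.

(ii) Let $E$ be such a ring. By Lemma~\ref{lem:discrete}, $\Map(E^{\otimes m},E)$ is discrete for all $m\geq 0$. So the endomorphism operad of $E$ in $\C$ agrees with its endomorphism operad in $\h\C$.
\end{proof}

\begin{corollary}[$\E_\infty$-universality]\label{cor:universality}
If $E\in\CAlg(\C)$ is coconnective, then $\Map_{\CAlg(\C)}(M,E)$ is the set of orientations of $E$.
\end{corollary}

\begin{proof}
Both sides are empty if $E$ is not orientable. Otherwise, combine Proposition~\ref{prop:rigidity}(i) with \cite[Theorem 7.5]{AHI}.
\end{proof}

\begin{example}
The motivic Brown--Peterson spectrum is a retract of $M$ as a homotopy ring \cite{Vezzosi}. By Proposition~\ref{prop:rigidity}, it has a unique $\E_\infty$-refinement, and it is a retract of $M$ in $\CAlg(\C)$.
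\end{example}

\section{Realization of formal groups}

Let $E$ be a homotopy ring in $\C$. A \emph{coordinate} on $E$ is a class $x\in\tilde E^{0,0}(\P^\infty)$ whose restriction to $\P^1$ is a unit $\beta\in\pi_{2,1}E$. Writing $x=\beta c$, this is the same as a Bott element together with an orientation. We call $E$ \emph{periodic orientable} if it admits a coordinate. In that case, the projective bundle formula shows that $G_E=\Spf E^{0,0}(\P^\infty)$ is a formal group over $\pi_0\Gamma(E)$, whose coordinates are exactly the coordinates on $E$. By \cite[Corollary 7.8]{AHI}, these are in bijection with the morphisms of homotopy rings $P\to E$. Note also that $\pi_{a,b}E\simeq\pi_{a-2b}\Gamma(E)$.

A morphism $(R,G)\to(R',G')$ in $\FG$ is a ring map $R\to R'$ together with an isomorphism $G'\simeq G_{R'}$. With this convention, $E\mapsto(\pi_0\Gamma(E),G_E)$ is a covariant functor.

By Proposition~\ref{prop:coefficients}, the $\E_\infty$-ring
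\[
A=\Gamma(P)
\]
is discrete. It is the ungraded ring $\L_{(p)}$, and the formal group law of the canonical coordinate on $P$ is the universal one. In particular, $P$ is an $\E_\infty$-algebra over the ordinary ring $\L_{(p)}$.

\begin{definition}
Let $\mathcal E\subset\CAlg(\C)$ be the full subcategory of cellular periodic orientable algebras $E$ such that $\Gamma(E)$ is discrete.
\end{definition}

\begin{lemma}\label{lem:universal}
Let $F$ be a formal group law over a $\Zp$-algebra $R$, classified by $A\to R$, and let $G$ be its formal group.
\begin{enumerate}
\item The algebra $E=P\otimes_AR$ belongs to $\mathcal E$, and $(\Gamma(E),G_E)=(R,G)$.
\item For every coconnective periodic orientable $E'\in\CAlg(\C)$, the map
\[
\Map_{\CAlg(\C)}(E,E')\to\Hom_\FG\bigl((R,G),(\pi_0\Gamma(E'),G_{E'})\bigr)
\]
is an isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The functor $N\mapsto P\otimes_AN$ on $A$-modules preserves colimits, so it takes cellular values. The natural map $N\to\Gamma(P\otimes_AN)$ is an isomorphism for $N=A$, hence for all $N$. The map $P\to E$ gives $E$ a coordinate with formal group law $F$.

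(ii) Let $R'=\pi_0\Gamma(E')$. Since $E$ is a pushout, we have
\[
\Map_{\CAlg(\C)}(E,E')\simeq\Map_{\CAlg(\C)}(P,E')\times_{\Map_{\CAlg(\Sp)}(A,\Gamma(E'))}\Map_{\CAlg(\Sp)}(R,\Gamma(E')).
\]
By Proposition~\ref{prop:rigidity}(i), the first factor is the set of coordinates on $G_{E'}$. The rings $A$ and $R$ are discrete, and the connective cover of $\Gamma(E')$ is $R'$. So the other two anima are the sets of ring maps $A\to R'$ and $R\to R'$. The fiber product is therefore the set of pairs $(x',f)$, where $x'$ is a coordinate on $G_{E'}$ and $f\colon R\to R'$ sends $F$ to the formal group law of $x'$. Such a pair is precisely a morphism $(R,G)\to(R',G_{E'})$.
\end{proof}

\begin{theorem}[Realization of formal groups]\label{thm:realization}
The functor $\mathcal E\to\FG$, $E\mapsto(\Gamma(E),G_E)$, is an equivalence. Its inverse $(R,G)\mapsto E(R,G)$ satisfies base change: for every morphism $(R,G)\to(R',G')$, the induced map
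\[
E(R,G)\otimes_RR'\to E(R',G')
\]
is an isomorphism.
\end{theorem}

\begin{proof}
The functor is essentially surjective by Lemma~\ref{lem:universal}(i). Let $E\in\mathcal E$ and choose a coordinate on it. By Lemma~\ref{lem:universal}(ii), there is a map $P\otimes_A\Gamma(E)\to E$ inducing the identity on $\Gamma$. Both sides are cellular and periodic, so this map is an isomorphism. Thus every object of $\mathcal E$ has the form considered in Lemma~\ref{lem:universal}, and part (ii) of that lemma gives full faithfulness. The base change map is likewise a map of cellular periodic algebras that induces the identity of $R'$ on $\Gamma$.
\end{proof}

\begin{example}\label{ex:examples}
\leavevmode
\begin{enumerate}
\item We have $\K(\F_p)_{(p)}=\Zp$ by \cite{Quillen}. Hence $\KGL_{(p)}\in\mathcal E$, and $\KGL_{(p)}\simeq E(\Zp,\widehat\G_m)$.
\item By Corollary~\ref{cor:universality}, the orientation of $\HZ_{(p)}$ is an $\E_\infty$-map $M\to\HZ_{(p)}$. The periodization
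\[
P\otimes_M\HZ_{(p)}=\bigoplus_{n\in\Z}\Sigma^{2n,n}\HZ_{(p)}
\]
is cellular by Theorem~\ref{thm:BH}. So it is $E(\Zp,\widehat\G_a)$.
\item By base change, periodic mod $p$ motivic cohomology is $E(\F_p,\widehat\G_a)$. Its anima of $\E_\infty$-automorphisms is the discrete group of power series $\sum_{i\geq 0}a_ix^{p^i}$ with $a_i\in\F_p$ and $a_0\neq0$.
\item If $G$ is a formal group of height $n<\infty$ over a perfect field $\kappa$ of characteristic $p$, then $E(\kappa,G)$ is a periodic algebraic Morava K-theory. Its anima of $\E_\infty$-automorphisms is the discrete group $\mathrm{Aut}(\kappa,G)$.
\end{enumerate}
\end{example}

\begin{remark}\label{rmk:cech}
Since $P$ is free, the algebras $P^{\otimes n+1}$ belong to $\mathcal E$. They are therefore coproducts in $\mathcal E\simeq\FG$. It follows that $\Spec\Gamma(P^{\otimes\bullet+1})$ is the nerve of the groupoid of formal group laws and their isomorphisms, that is, the \v Cech nerve of $\Spec A\to\Mfg$.
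\end{remark}

\section{The Conner--Floyd isomorphism and orientations}

Let $\iota\colon\C\to\MS_{\F_p}$ be the inclusion of the $p$-local $\A^1$-invariant objects. It is lax symmetric monoidal, being right adjoint to a symmetric monoidal localization. It preserves colimits, because $\A^1$-invariance is tested on compact objects. For $f\colon X\to\Spec\F_p$ we set $Y_X=f^*\iota Y$. We write $\Gamma(X,-)=\map_{\MS_X}(\1,-)$, and $\Gamma(X,Y)=\Gamma(X,Y_X)$ for $Y\in\C$. If $X$ is qcqs, the unit of $\MS_X$ is compact, so $\Gamma(X,-)\colon\C\to\Sp$ is lax symmetric monoidal and preserves colimits.

Every formal group admits a coordinate Zariski-locally, and modules satisfy Zariski descent. Using Remark~\ref{rmk:cech}, we obtain
\begin{equation}\label{eqn:QCoh}
\QCoh(\Mfg)\simeq\lim_{(R,G)\in\FG}\mathrm D(R)\simeq\Tot\mathrm D(\Gamma(P^{\otimes\bullet+1})).
\end{equation}

\begin{theorem}[$\E_\infty$ Conner--Floyd isomorphism]\label{thm:CF}
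Let $X$ be a qcqs derived $\F_p$-scheme. The functor
\[
(R,G)\mapsto\Gamma(X,E(R,G))
\]
defines an object $\Cob(X)\in\CAlg(\QCoh(\Mfg))$, naturally in $X$. Its value at the universal formal group law is $\Gamma(X,P)$, and its value at $(\Zp,\widehat\G_m)$ is $\K(X)_{(p)}$. If $X$ is smooth, its value at $(\Zp,\widehat\G_a)$ is $\bigoplus_n\Zp(n)(X)[2n]$.
\end{theorem}

\begin{proof}
For an $R$-module $N$, the lax monoidal structure gives a natural map
\[
\Gamma(X,E(R,G))\otimes_RN\to\Gamma(X,E(R,G)\otimes_RN).
\]
Both sides preserve colimits in $N$ and they agree for $N=R$, so this map is an isomorphism. By the base change property in Theorem~\ref{thm:realization}, the given functor is thus a commutative algebra in the limit \eqref{eqn:QCoh}.

The algebra $\KGL\in\CAlg(\MS_{\F_p})$ is $\A^1$-invariant, since smooth $\F_p$-schemes are regular. Moreover, $\KGL$ is stable under arbitrary base change in $\MS$, because $\KGL\simeq\Sigma^\infty_{\P^1}\mathrm{Pic}_+[\beta^{-1}]$ as an $\E_\infty$-algebra \cite[Theorem 5.3.3]{AI}. Hence $\Gamma(X,\KGL_{(p)})\simeq\K(X)_{(p)}$ as $\E_\infty$-rings. The claimed values now follow from Example~\ref{ex:examples}(i,ii).
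\end{proof}

In the next theorem, $\MGL$ is the algebra of \cite{AHI}, with no localization applied.

\begin{theorem}[$\E_\infty$-orientations]\label{thm:orientations}
Let $S$ be a derived $\F_p$-scheme and let $P_S\to E$ be a morphism in $\CAlg(\MS_S)$. Let $\beta$ and $c$ be the induced Bott element and orientation of $E$. Then
\[
\Map_{\CAlg(\MS_S)}(\MGL,E)\simeq\prod_{i\geq 1}\G_a(\Gamma(S,E)),
\]
and a sequence of strict elements $(u_i)_{i\geq 1}$ has underlying orientation $c+\sum_{i\geq 1}u_i\beta^ic^{i+1}$.
\end{theorem}

\begin{proof}
Consider $B=\iota P\otimes\MGL\in\CAlg(\MS_{\F_p})$. By \cite[Corollary 7.10]{AHI}, it is the free $\iota P$-module on the monomials in the elements $x_i=b_i\beta^{-i}$, $i\geq 1$. Its $\E_\infty$-ring of global sections is therefore the discrete ring $A[x_1,x_2,\dotsc]$. Let $Q=\bigoplus_{i\geq 1}\N$. The monomials define an $\E_\infty$-map $\Sigma^\infty_+Q\to A[x_1,x_2,\dotsc]$, and hence an isomorphism of $\E_\infty$-algebras over $\iota P$
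\[
\iota P\otimes\Sigma^\infty_+Q\simeq\iota P\otimes\MGL.
\]
Since $\MGL$ is stable under base change, we get $P_S\otimes\Sigma^\infty_+Q\simeq P_S\otimes\MGL$. Taking $P_S$-algebra maps to $E$ gives
\[
\Map_{\CAlg(\MS_S)}(\MGL,E)\simeq\Map_{\CAlg(\Sp)}(\Sigma^\infty_+Q,\Gamma(S,E)).
\]
The right-hand side is the asserted product, as $\Sigma^\infty_+Q$ is the coproduct of the algebras $\Sigma^\infty_+\N$. The last claim follows from the formula $c_\MGL=c+\sum_{i\geq1} b_ic^{i+1}$ of \cite[Proposition 7.9]{AHI}.
\end{proof}

\section{The structured Snaith theorem}

Over a general base the elements $x_i$ used above need not be strict. However, $\N$ is a free $\E_1$-monoid, so the same argument still produces $\E_1$-maps.

\begin{lemma}\label{lem:E1}
Let $B$ be an $\E_\infty$-ring and let $x_0,x_1,x_2,\dotsc\in\pi_0B$, with $x_0$ a unit. Let $Q'=\Z\oplus\bigoplus_{i\geq1}\N$. Then there is an $\E_1$-map $\Sigma^\infty_+Q'\to B$ sending the $i$th generator to $x_i$.
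\end{lemma}

\begin{proof}
The monoids $\N$ and $\Z$ are the free $\E_1$-monoid and the free $\E_1$-group on a point. This gives $\E_1$-maps $\phi_0\colon\Sigma^\infty_+\Z\to B$ and $\phi_i\colon\Sigma^\infty_+\N\to B$ classifying the $x_i$. Since $B$ is commutative, its multiplication $\mu\colon B\otimes B\to B$ is an $\E_1$-map. Set $\psi_0=\phi_0$ and $\psi_n=\mu\circ(\psi_{n-1}\otimes\phi_n)$. By unitality, $\psi_n$ extends $\psi_{n-1}$ as an $\E_1$-map. The sequential colimit of the $\psi_n$ is the desired map.
\end{proof}

\begin{proposition}\label{prop:E1}
Let $S$ be a derived scheme and let $E\in\CAlg(\MS_S)$. Every morphism of homotopy rings $\PMGL\to E$ lifts to an $\E_1$-map.
\end{proposition}

\begin{proof}
Let $\beta_E$ and $c_E$ be the images of the Bott element $\beta$ and the orientation $c$ of $\PMGL$. In $B=E\otimes\PMGL$ we have $c=c_E+\sum_{i\geq1} b_ic_E^{i+1}$. Set $x_0=\beta\beta_E^{-1}$ and $x_i=b_i\beta_E^{-i}$ for $i\geq 1$. By \cite[Corollary 7.10]{AHI} and the decomposition $\PMGL\simeq\bigoplus_n\Sigma^n_{\P^1}\MGL$, the $E$-module $B$ is free on the monomials in $x_0^{\pm1},x_1,x_2,\dotsc$. Lemma~\ref{lem:E1} applied to $\Gamma(S,B)$ thus gives an isomorphism of $\E_1$-algebras over $E$
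\[
E\otimes\Sigma^\infty_+Q'\simeq B.
\]
Applied to the elements $1,0,0,\dotsc$ of $\pi_0\Gamma(S,E)$, the lemma gives an $E$-linear $\E_1$-map $E\otimes\Sigma^\infty_+Q'\to E$. The composite
\[
\PMGL\to B\simeq E\otimes\Sigma^\infty_+Q'\to E
\]
is an $\E_1$-map sending $\beta$ to $\beta_E$ and $c$ to $c_E$. By \cite[Corollary 7.8]{AHI}, it is homotopic to the given map.
\end{proof}

\begin{theorem}[Structured Snaith theorem]\label{thm:Snaith}
For every derived scheme $S$, the Snaith isomorphism $\sigma$ lifts to an isomorphism of $\E_1$-algebras in $\MS_S$. If $S$ is an $\F_p$-scheme, then $\Sph_S\otimes\sigma$ lifts canonically to an isomorphism of $\E_\infty$-algebras.
\end{theorem}

\begin{proof}
The first claim is Proposition~\ref{prop:E1} for $E=\Sigma^\infty_{\P^1}\Vect_{\infty,+}[\beta^{-1}]$.

For the second, we may assume by base change that $S=\Spec\F_p$. Let $\ell\colon\MS_{\F_p}\to\C$ be the left adjoint of $\iota$. The algebra $\ell E$ is isomorphic to $P$ as a homotopy ring, so it is coconnective and orientable. By Proposition~\ref{prop:rigidity}(i), $\ell\sigma\colon P\to\ell E$ has a unique $\E_\infty$-refinement.

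It remains to check that the natural $\E_\infty$-map $\iota\Sph\otimes Y\to\iota\ell Y$ is an isomorphism for $Y=\PMGL$ and $Y=E$. It becomes an isomorphism after applying $\ell$, so it suffices to show that $\iota\Sph\otimes Y$ is $\A^1$-invariant. This holds if $Y$ is dualizable, since $\iota\Sph\otimes Y$ is then the internal mapping object from $Y^\vee$ to $\iota\Sph$. Hence it holds for colimits of dualizable objects. By \cite{Atiyah}, $\MGL$ is such a colimit, and therefore so is $\PMGL\simeq E$.
\end{proof}

The last paragraph also proves the formula $P_S\simeq\Sph_S\otimes\PMGL$ stated in the introduction.

\section{Descent to the sphere}

In this section $p$ is odd. Let $I$ be the fiber of the unit map $\Sph\to M$.

\begin{lemma}\label{lem:I}
The object $I$ is connective and cellular, and the map $I^{\otimes n}\to\Sph$ factors through an $n$-connective object.
\end{lemma}

\begin{proof}
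By \cite[Theorem 3.8]{Hoyois}, the unit induces an isomorphism $\tau_{\leq0}(\Sph/\eta)\simeq\tau_{\leq0}M$. The Hopf map $\eta$ lies in a group isomorphic to the Witt group of $\F_p$ \cite{MorelPi0}. This is a $2$-group, so $\eta=0$ in $\C$. Hence $\tau_{\leq0}\Sph\simeq\tau_{\leq0}M$. It follows that $I$ is connective and that $I\to\Sph\to\tau_{\leq0}\Sph$ is zero. So $I^{\otimes n}\to\Sph$ factors through $(\tau_{\geq1}\Sph)^{\otimes n}$. Finally, $I$ is cellular because $M$ is.
\end{proof}

As in Theorem~\ref{thm:CF}, the formula $\Phi(Y)(R,G)=\Gamma(E(R,G)\otimes Y)$ defines a colimit-preserving lax symmetric monoidal functor $\Phi\colon\C\to\QCoh(\Mfg)$. Since $\tilde E^{0,0}(\P^1)$ is the cotangent space of $G_E$ at the origin, we have $\Phi(\Sigma^{-2,-1}\Sph)=\omega$. By periodicity, the map $\Phi(Y)\otimes\Phi(Z)\to\Phi(Y\otimes Z)$ is an isomorphism when $Y$ is a sphere, hence whenever $Y$ is cellular.

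\begin{theorem}[Descent]\label{thm:descent}
\leavevmode
\begin{enumerate}
\item If $X$ is smooth of finite type over $\F_p$, then $\Gamma(X,\Sph)\simeq\mathrm R\Gamma(\Mfg,\Cob(X))$ as $\E_\infty$-rings.
\item The functor $\Phi$ is fully faithful on compact cellular objects. In particular,
\[
\pi_{a,b}(\Sph/p^r)\simeq H^{2b-a}(\Mfg,\omega^b/p^r).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Y\in\C$ be bounded below. We claim that the two maps
\[
\Gamma(X,Y)\to\Tot\Gamma(X,M^{\otimes\bullet+1}\otimes Y)\to\Tot\Gamma(X,P^{\otimes\bullet+1}\otimes Y)
\]
are isomorphisms. The fiber of the first is the limit of the tower $\Gamma(X,I^{\otimes n}\otimes Y)$. By Lemma~\ref{lem:I}, an $m$-fold transition map in this tower factors through a spectrum whose connectivity tends to infinity with $m$. So the towers of homotopy groups are pro-zero, and the limit vanishes.

For the second map, compare both sides with the totalization of the bicosimplicial spectrum
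\[
\Gamma(X,M^{\otimes\bullet+1}\otimes P^{\otimes\bullet+1}\otimes Y).
\]
It suffices to know that every $M$-module $N$ is the limit of both $M^{\otimes\bullet+1}\otimes N$ and $P^{\otimes\bullet+1}\otimes N$. The first diagram is split. The second is a retract of the split diagram associated with the $P$-module $P\otimes_MN$. This proves the claim.

By \eqref{eqn:QCoh}, the case $Y=\Sph$ is (i). The case $X=\Spec\F_p$ gives $\Gamma(Y)\simeq\mathrm R\Gamma(\Mfg,\Phi(Y))$. Compact cellular objects are bounded below, dualizable, and closed under duals and tensor products, and $\Phi$ is symmetric monoidal on them. This gives (ii).
\end{proof}

To pass to other fields we use the theorem of Geisser and Levine \cite{GL}: if $k$ is a field of characteristic $p$, then $H^a(k,\Z/p(b))$ is $\K_b^{\mathrm M}(k)/p$ for $a=b$ and is zero otherwise.

\begin{theorem}[Geisser--Levine theorem for the sphere]\label{thm:fields}
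Let $k$ be a field of odd characteristic $p$ and let $r\geq 1$. A basis of $\K_*^{\mathrm M}(k)/p$ consisting of symbols determines isomorphisms
\[
\pi_{a,b}(\Sph/p^r)(k)\simeq\bigoplus_{j\geq 0}H^{2b-a+j}(\Mfg,\omega^{b+j}/p^r)\otimes\K^{\mathrm M}_j(k),
\]
where the tensor product is the ordinary one of abelian groups.
\end{theorem}

\begin{proof}
Let $f\colon\Spec k\to\Spec\F_p$ be the structure map, and let $f^*\dashv f_*$ be the associated adjunction on $\SH(-)_{(p)}$. Each basis element $s=\{a_1,\dotsc,a_j\}$, of degree $\lvert s\rvert=j$, lifts to the class in $\pi_{-j,-j}(\Sph)(k)$ defined by the $k$-point $(a_1,\dotsc,a_j)$ of $\G_m^{\wedge j}$. Multiplication by these classes defines a functor
\[
C(Y)=\cofib\Bigl(\bigoplus_s\Sigma^{-\lvert s\rvert,-\lvert s\rvert}Y\to f_*f^*Y\Bigr)
\]
on $\C$. It preserves colimits and commutes with bigraded suspensions. If $Y$ is $n$-connective, then $\pi_{**}C(Y)$ vanishes in stems $<n$. By the theorem of Geisser and Levine, $\pi_{**}C(\HZ/p)=0$.

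Suppose that $\pi_{**}C(M/p)\neq0$, and let $d$ be its lowest nonzero stem. By \eqref{eqn:tower} and induction on $n$, the map $C(M/p)\to C(M_n/p)$ is an isomorphism in stems $\leq d$. In the colimit, this contradicts $\pi_{**}C(\HZ/p)=0$. Hence $\pi_{**}C(M/p)=0$, and so $\pi_{**}C(M/p\otimes Y)=0$ for every cellular $Y$.

Taking $Y$ to be a tensor power of $I$, we see that $C(I^{\otimes n}/p)\to C(\Sph/p)$ induces an isomorphism on $\pi_{**}$ for all $n$. By Lemma~\ref{lem:I}, it induces zero in stems $<n$. Therefore $\pi_{**}C(\Sph/p)=0$, and by induction on $r$ also $\pi_{**}C(\Sph/p^r)=0$. This means that
\[
\pi_{a,b}(\Sph/p^r)(k)\simeq\bigoplus_s\pi_{a+\lvert s\rvert,b+\lvert s\rvert}(\Sph/p^r).
\]
The group $\K^{\mathrm M}_*(k)$ has no $p$-torsion \cite{Izhboldin}, so the chosen symbols form a basis of the $\Z/p^r$-module $\K_*^{\mathrm M}(k)/p^r$. We conclude by Theorem~\ref{thm:descent}(ii).
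\end{proof}

\end{document}
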